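\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\IG}{I_{\Gamma,w}}

\title[The X-ray transform for non-trapping families of curves]{The X-ray transform for non-trapping families\\ of curves with conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the weighted X-ray transform over a reversible family of curves in dimension $n\ge3$, with no restriction on conjugate points. We prove injectivity and a stability estimate for every analytic non-trapping system, and a sharp stability estimate for an open dense set of smooth non-trapping metrics with strictly convex boundary.
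\end{abstract}

\maketitle

\section{Introduction}

Consider a compact $n$-dimensional manifold $M$ with boundary, and an open family $\Gamma$ of curves which cross $M$ and solve an equation $\ddot\gamma=G(\gamma,\dot\gamma)$. Given a complex weight $w$ without zeros, set
\[
\IG f(\gamma)=\int w(\gamma(t),\dot\gamma(t))\,f(\gamma(t))\,\dd t,\qquad \gamma\in\Gamma .
\]
Frigyik, Stefanov and Uhlmann \cite{FSU} proved that $\IG$ is injective for analytic $\Gamma$ and $w$, provided that each covector is normal to a curve of $\Gamma$ without conjugate points. They deduced injectivity and stability for generic systems with that property. We show that for reversible non-trapping systems in dimension $n\ge3$, the hypothesis on conjugate points can be removed. In particular, the geodesic X-ray transform is injective on every compact analytic non-trapping manifold of dimension $n\ge3$.

Paternain, Salo and Uhlmann \cite{PSU} conjectured that the geodesic X-ray transform is injective on all non-trapping manifolds with strictly convex boundary. This is known for simple manifolds, by work going back to Mukhometov \cite{Mu}, and in the setting of \cite{FSU,SU1}. Uhlmann and Vasy \cite{UV} proved it for $n\ge3$ when $M$ is foliated by strictly convex hypersurfaces; see Zhou's appendix there for general curves, and \cite{PSUZ} for weights. Mazzucchelli, Salo and Tzou \cite{MST} proved it for analytic surfaces, where such a foliation always exists. For $n\ge3$, even a simple manifold may have none \cite{A}. It is also shown in \cite{MST} that an analytic singularity is recovered wherever the pointwise Bolker condition holds; see \cite{JR} for a survey.

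Where the Bolker condition fails, singularities at conjugate points may cancel. On surfaces they do \cite{MSU}. For $n\ge3$, cancellation has been ruled out under additional assumptions on the conjugate locus \cite{SU2,HU}. With smooth weights, injectivity can fail even for lines in the plane \cite{B}.

In the analytic case we assume neither the Bolker condition nor any convexity. Together with \cite{MST}, our result proves the conjecture, for functions, for analytic metrics in all dimensions. For smooth metrics and $n\ge3$ we prove it on an open dense set. We do not settle it for an arbitrary smooth metric, and we do not consider tensor fields.

The idea of the proof is the following. If $\IG f=0$, then on each curve normal to a singularity $(x,\xi)$ of $f$, that singularity must be cancelled by one lying ahead of $x$ or behind it. For $n\ge3$ the curve can be turned around continuously while it stays normal to $\xi$. If the cancelling singularity persisted during the turn, there would always be one ahead, and the curve could never leave $M$. The difficulty is that it may disappear, with another one taking its place on the other side of $x$. We show that such an exchange requires a singularity that propagates in fewer directions, and we exclude it by induction. For this we use the modules with regular singularities of Kashiwara and Oshima \cite{KO}. D'Agnolo and Schapira \cite{DS} applied such modules to integral geometry in the complex domain, under a hypothesis of Bolker type.

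\section{Statement of the main results}

Let $X$ be a connected real analytic manifold of dimension $n$ without boundary, and let $M\subsetneq X$ be any compact set. Denote by $SX$ the bundle of oriented tangent directions. A \emph{generator} is a vector field $\mathbf G$ on an open subset of $SX$ whose projection to $X$ at each $(x,v)$ is a non-zero vector of direction $v$. By a curve we mean the projection $\gamma:[l^-,l^+]\to X$ of an integral curve of $\mathbf G$, up to a shift of the parameter. The weight $w$ is a function on the domain of $\mathbf G$.

We consider sets $\Gamma$ of curves with endpoints outside $M$, subject to two conditions.
\begin{itemize}
\item[($\Gamma1$)] A curve of $\Gamma$ stays in $\Gamma$ after a small change of its initial condition and of $l^\pm$.
\item[($\Gamma2$)] If two segments $\gamma|_{[l^-,l^+]}$ and $\gamma|_{[m^-,m^+]}$ of one trajectory are in $\Gamma$ and share a time $t$ with $\gamma(t)\in M$, then $\gamma|_{[l^-,m^+]}\in\Gamma$.
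\end{itemize}
In \cite{FSU}, two such segments have the same part in $M$, so ($\Gamma2$) can be arranged there without changing the data. We call $\Gamma$ \emph{analytic} if $\mathbf G$ is analytic. We call it \emph{reversible} if each of its curves, traced backwards and suitably reparametrized, is again in $\Gamma$.

Given $\gamma\in\Gamma$, choose a small analytic hypersurface $H\subset SX$ transversal to the lift of $\gamma$. The nearby curves $\gamma_z$, $z\in H$, form a \emph{chart} of $\Gamma$. The map $(z,t)\mapsto\gamma_z(t)$ is a submersion. Hence $\IG f$ is a distribution in each chart, for every distribution $f$ supported in $M$.

As in \cite{FSU}, a point $\gamma_{x,v}(t)$, $t\ne0$, is \emph{conjugate} to $x$ if the differential of $(t,v)\mapsto\gamma_{x,v}(t)$ is singular there. For $x\in M$ and $\xi\in T^*_xX\setminus0$, put
\[
S(x,\xi)=\{v\in S_xX;\ \xi(v)=0,\ \text{some $\gamma\in\Gamma$ passes through $x$ with direction $v$}\}.
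\]
This is an open subset of a sphere of dimension $n-2$.

\begin{definition}\label{def_adm}
The family $\Gamma$ is \textbf{admissible} if at each such $(x,\xi)$ at least one of the following holds:

(i) some $\gamma\in\Gamma$ through $x$, normal to $\xi$, has no point conjugate to $x$;

(ii) $\Gamma$ is reversible, and $S(x,\xi)$ is non-empty and connected.
\end{definition}

The regular families of \cite{FSU} satisfy (i) everywhere, so the next theorem contains \cite[Theorem~1]{FSU}. Condition (ii) does not involve conjugate points.

\begin{theorem}\label{thm_inj}
Let $\Gamma$ be analytic and admissible, and let $w$ be analytic without zeros. If $f\in\mathcal D'(X)$ is supported in $M$ and $\IG f=0$, then $f=0$.
\end{theorem}

\begin{theorem}\label{thm_stab}
Let $\Gamma$ and $w$ be as in Theorem~\ref{thm_inj}. For each $s\in\R$ there are constants $C$, $N$, and a finite union $\Gamma_0$ of compact subsets of charts, such that
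\[
\|f\|_{H^s}\le C\|\IG f\|_{C^N(\Gamma_0)}
\]
for all $f\in C^\infty(X)$ supported in $M$.
\end{theorem}

The proof gives no bound on $N$. On surfaces with conjugate points, no estimate of this kind holds for the unweighted geodesic transform \cite{MSU}.

\medskip
\textbf{Example (non-trapping systems).} Let $\mathbf G$ be defined on all of $SX$. Call $M$ \emph{non-trapping} if no trajectory stays in $M$ for all $t\ge0$ or for all $t\le0$. Let $\Gamma$ consist of all curves with endpoints outside $M$. Then $S(x,\xi)$ is the whole sphere $S^{n-2}$. So $\Gamma$ is admissible whenever it is reversible and $n\ge3$.

This applies to geodesics. If $\partial M$ is smooth, almost every geodesic meets it transversally, by Sard's theorem. For $f\in L^1(M)$, the integrals over the geodesic chords of $M$ therefore determine $\IG f$, and we obtain the following.

\begin{corollary}
Let $(M,g)$ be a compact non-trapping Riemannian manifold with boundary, of dimension $n\ge3$. Assume that $g$ and the weight $w$ are analytic in a neighborhood of $M$, and that $w$ has no zeros. Then the weighted geodesic X-ray transform is injective on $L^1(M)$.
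\end{corollary}

Reversibility cannot be dropped. Identify $\R^{2m}$ with $\mathbf C^m$, fix $e$ with $0<|e|<1$, and take the curves $\gamma(t)=x+te+\exp(\mathrm it)\,\omega$, $|\omega|=1$. They form an analytic non-trapping system, and $\gamma(t+2\pi)=\gamma(t)+2\pi e$. Let $M$ be the ball of radius $20$ about $0$. Then $I_{\Gamma,1}$ annihilates $\phi-\phi(\,\cdot-2\pi e)$ for every $\phi$ supported in the unit ball.

We turn to smooth metrics. Let $M_1$ be a compact connected manifold with boundary, with a fixed analytic atlas, and let $M$ be a compact subset of its interior. Let $\mathcal G$ be the set of smooth non-trapping metrics on $M_1$ with strictly convex boundary; it is open in $C^\infty$. We write $I_{g,w}$ for the transform over the maximal geodesics of $g$, parametrized by the set $\partial_-SM_1$ of inward directions.

\begin{theorem}\label{thm_gen}
Let $n\ge3$. Among the pairs $(g,w)$ with $g\in\mathcal G$ and $w$ smooth without zeros, there is a set, open and dense in $C^\infty$, on which
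\begin{equation}\label{est}
\|f\|_{L^2(M)}\le C\|I_{g,w}f\|_{H^{1/2}(\partial_-SM_1)},\qquad f\in L^2(M),
\end{equation}
with a locally uniform constant $C$. For a fixed analytic $w$ without zeros, for instance $w=1$, the same holds for an open dense set of $g\in\mathcal G$.
\end{theorem}

\section{Injectivity for analytic systems}

Theorem~\ref{thm_inj} is a consequence of the following statement.

\begin{proposition}\label{pr_reg}
Let $\Gamma$ and $w$ be as in Theorem~\ref{thm_inj}, and let $f\in\mathcal D'(X)$ be supported in $M$. If $\IG f$ is analytic, respectively smooth, then $f$ is analytic, respectively smooth, in $X$.
\end{proposition}

We treat the two cases together. In the first, $\cC$ is the sheaf of Sato's microfunctions. In the second, it is the sheaf of distributions modulo microlocally smooth ones. The germ $u_\rho\in\cC_\rho$ of a distribution thus vanishes exactly when $\rho$ is outside its analytic, respectively smooth, wave front set. Conic sets are regarded as subsets of the cosphere bundle, and dimensions are counted there. The facts we use about quantized canonical transformations are listed in section~\ref{sec_reg}.

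\subsection{The contribution of one covector}
The geometry in this subsection is well known; compare \cite{MSU,MST}. Fix $\gamma\in\Gamma$ and a chart $H$. A non-zero covector $\rho=(\gamma(t),\xi)$ normal to $\dot\gamma(t)$ \emph{defines} the covector
\[
\zeta=\xi\cdot\partial_z\gamma_z(t)\in T^*_\gamma H .
\]
For fixed $t$, the map $\xi\mapsto\zeta$ is injective. Two such covectors, at different times, are \emph{partners} on $\gamma$ if they define the same $\zeta$. This relation depends neither on the chart nor on the parametrization of the curves, so it is preserved when $\gamma$ is reversed. Partners lie over conjugate points, because $\zeta$ annihilates all variations of $\gamma$ through curves that pass through $\gamma(t)$.

\begin{lemma}\label{lem_fio}
There are an analytic homogeneous canonical transformation $\kappa$, from a neighborhood of $(0,0;\rho)$ in $T^*(\R^{n-2}_y\times X)$ to a neighborhood of $\zeta$, and a quantization $\Phi$ of $\kappa$, with the following properties.

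(a) A short arc about $\gamma(t)$ contributes $\Phi(1\otimes f)$ to $\IG f$, microlocally near $\zeta$.

(b) For $\rho'$ near $\rho$, the variable $y$ parametrizes the curves near $\gamma$ normal to $\rho'$, and $\kappa(y,0;\rho')$ is the covector that $\rho'$ defines on the corresponding curve.

(c) There is $\eps>0$ such that on these curves, $\rho'$ has no partner within time $\eps$.
\end{lemma}

\begin{proof}
Choose coordinates $x=(x',x^n)$ in which $\gamma(t)=0$, $\dot\gamma(t)=\partial/\partial x^n$ and $\xi=\dd x^1$. The nearby curves are graphs
\[
x^n=s,\qquad x'=h(s,a,\theta)=a+s\theta+O(s^2),
\]
and $(a,\theta)\in\R^{2n-2}$ are analytic coordinates on $H$. Put $\theta''=(\theta^2,\dots,\theta^{n-1})$, $\tilde w=w\,\dd t/\dd s$, and
\[
\Phi F(a,\theta)=\int\tilde w(s,a,\theta)\,F\big(\theta'',h(s,a,\theta),s\big)\,\dd s .
\]
Then (a) holds. The kernel of $\Phi$ is a non-vanishing analytic multiple of the delta function of a submanifold. Its canonical relation is parametrized by $(a,\theta,s,\xi',\eta)$, and relates the point
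\[
y=\theta'',\quad\eta,\quad x=(h,s),\quad\xi=(\xi',-\xi'\cdot\partial_sh)
\]
to the covector at $(a,\theta)$ with components
\[
\xi'\cdot\partial_ah=\xi'+O(s^2),\qquad \xi'\cdot\partial_\theta h+(0,\eta)=s\xi'+(0,\eta)+O(s^2).
\]
Near $s=0$, $\xi'=(1,0,\dots,0)$, $\eta=0$, the parameters are therefore coordinates on $T^*H$. So the relation is the graph of a canonical transformation $\kappa$, and $\Phi$ quantizes it. Setting $\eta=0$ gives (b). A partner with small $s$ has $\xi'$ close to $(1,0,\dots,0)$, so (c) follows from the injectivity of $\kappa$.
\end{proof}

By (c) and compactness, a covector has only finitely many partners on $\gamma$.

Pulling $f$ back to a thin tube around $\gamma$, we may assume that $\gamma$ is embedded. The wave front set of $\IG f$ consists of covectors defined by points of the wave front set of $f$ \cite[Theorems~8.2.13 and 8.5.5]{H}. Split $f$ into three parts by smooth cutoffs on the tube, with the cuts near $\gamma(t\pm\eps/2)$. Near $\zeta$ we get
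\begin{equation}\label{split}
\IG f=u^-+u^0+u^+,\qquad u^0=\Phi(1\otimes f).
\end{equation}
At each point $\kappa(y,0;\rho)$ with $y$ small, the germ of $u^+$ is the finite sum of the contributions $\Phi_j(1\otimes f)$ of the later partners of $\rho$ on the corresponding curve. The germ of $u^-$ is the same sum over the earlier partners.

\subsection{The induction}
In section~\ref{sec_depth} we define what it means for a germ $u\in\cC_\rho$ to have \emph{depth at least $d$}. To such a germ we attach a finite set $\cV_d(u)$ of germs at $\rho$ of $d$-dimensional analytic submanifolds. Roughly speaking, all parts of $u$ propagate in at least $d$ directions, and $\cV_d(u)$ lists the manifolds along which some part propagates in exactly $d$. Both notions are invariant under quantized canonical transformations. We need only the following properties.

\begin{proposition}\label{pr_depth}
\

(a) Every germ has depth at least $0$. The zero germ has depth at least $d$ for all $d$, and $\cV_d(0)=\emptyset$. On a manifold of dimension $n$, no other germ has depth at least $n$. If $u$ has depth at least $d$ and $\cV_d(u)=\emptyset$, then $u$ has depth at least $d+1$.

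(b) If $u_1,\dots,u_m$ have depth at least $d$, then so does any linear combination $u$ of them, and $\cV_d(u)\subset\bigcup_j\cV_d(u_j)$.

(c) If $u\in\cC_\rho$ has depth at least $d$, then $1\otimes u$ has depth at least $d+k$ at $(y,0;\rho)\in T^*(\R^k\times X)$, and
\[
\cV_{d+k}(1\otimes u)=\{\R^k\times Y;\ Y\in\cV_d(u)\}.
\]
Here $\R^k$ stands for the zero section of $T^*\R^k$.

(d) Let $u$ be a section of $\cC$ of depth at least $d$ at $\rho$. Then it has depth at least $d$ near $\rho$. If $V\ni\rho$ is an analytic submanifold of dimension $d$, then for all $\rho_1\in V$ near $\rho$,
\[
V\in\cV_d(u_{\rho_1})\iff V\in\cV_d(u_\rho).
\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{pr_reg}]
All germs of $\IG f$ vanish. We prove by induction that $f$ has depth at least $d$ everywhere; for $d=n$ this is the assertion. Assume it for some $d$, and put
\[
W=\{\rho;\ \cV_d(f_\rho)\neq\emptyset\}.
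\]
This set lies over $M$. By Proposition~\ref{pr_depth}(a), it is enough to show that it is empty.

Suppose that $\rho=(x,\xi)\in W$, fix $Y\in\cV_d(f_\rho)$, and put $e=d+n-2$. For $v\in S(\rho)$ choose $\gamma\in\Gamma$ through $(x,v)$, and let $\zeta$, $\kappa$, $u^0$, $u^\pm$ be as in \eqref{split}. Set
\[
V_v=\kappa(\R^{n-2}\times Y).
\]
This is the germ at $\zeta$ of the set of covectors that the points of $Y$ define on curves near $\gamma$.

The germs $u^\pm_\zeta$ do not depend on the choice of $\gamma$. Indeed, let $[l^-,l^+]$ and $[m^-,m^+]$ be two choices of the interval. By ($\Gamma2$), the left side of \eqref{split} vanishes for both $[l^-,l^+]$ and $[l^-,m^+]$. These have the same $u^-_\zeta$ and $u^0_\zeta$, hence the same $u^+_\zeta$. Finally, $u^-_\zeta=-u^0_\zeta-u^+_\zeta$.

By Proposition~\ref{pr_depth}(b) and (c), the three germs have depth at least $e$, and $V_v\in\cV_e(u^0_\zeta)$. Define
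\[
S^\pm=\{v\in S(\rho);\ V_v\in\cV_e(u^\pm_\zeta)\}.
\]
Since $u^0_\zeta=-u^-_\zeta-u^+_\zeta$, part (b) gives $S^+\cup S^-=S(\rho)$. Let $v\in S^+$. Applying (b) and (c) to the sum that represents $u^+_\zeta$, we see that on every curve of $\Gamma$ through $(x,v)$, the covector $\rho$ has a later partner in $W$. For $v\in S^-$ it has an earlier one. Thus (i) of Definition~\ref{def_adm} fails at $\rho$, and (ii) holds.

As $v$ varies near a given $v_0$, the point $\zeta$ moves in $V_{v_0}$, by Lemma~\ref{lem_fio}(b). Moreover, $V_v$ is the germ of that same manifold, and $u^\pm_\zeta$ are germs of fixed distributions. By Proposition~\ref{pr_depth}(d), the sets $S^\pm$ are open and closed. Since $S(\rho)$ is connected, one of them is all of $S(\rho)$.

It follows that $\rho$ has a later partner in $W$ on \emph{every} curve of $\Gamma$ normal to it. This is immediate if $S^+=S(\rho)$. If $S^-=S(\rho)$, apply the statement about earlier partners to the reversed curve.

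This holds for each $\rho\in W$. Fix one curve of $\Gamma$ normal to a point of $W$, and pass repeatedly to a later partner in $W$. We obtain infinitely many partners on that curve, which is impossible. Hence $W=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_inj}]
Proposition~\ref{pr_reg} shows that $f$ is analytic on the connected manifold $X$. It vanishes on the non-empty open set $X\setminus M$, hence everywhere.
\end{proof}

\section{The depth of a singularity}\label{sec_depth}

Here we prove Proposition~\ref{pr_depth}. The ray transform plays no role in this section.

\subsection{Modules with regular singularities}\label{sec_reg}
Let $\E$ be the sheaf of analytic microdifferential operators of finite order on an $n$-dimensional manifold, and let $\E(m)$ consist of those of order at most $m$. We use the following standard facts; see \cite{SKK,KKK,S}, and \cite{H} for the action on smooth singularities.

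\begin{itemize}
\item[(E1)] The sheaf $\E$ is coherent, the stalks of $\E$ and $\E(0)$ are Noetherian, and $\cC$ is an $\E$-module.
\item[(E2)] A real analytic homogeneous canonical transformation can locally be \emph{quantized}, that is, lifted to compatible isomorphisms of $\E$ and of $\cC$ which respect orders and principal symbols. An operator whose kernel is a non-vanishing analytic multiple of the delta function of an analytic submanifold is such a quantization wherever its canonical relation is a graph.
\item[(E3)] If a section $u$ of $\cC$ satisfies $D_{y_j}u=0$, then its support is locally invariant under translations in $y_j$.
\end{itemize}
A \emph{module} will mean a finitely generated left $\E_\rho$-module. By (E1), any finite diagram of modules extends to a diagram of coherent sheaves near $\rho$.

An \emph{involutive manifold} will mean $\Sigma=\{p_1=\dots=p_k=0\}$, where the $p_j$ are real, analytic and homogeneous of degree one, $\{p_i,p_j\}=0$ on $\Sigma$, and $\dd p_1,\dots,\dd p_k,\xi\cdot\dd x$ are linearly independent. Thus $0\le k\le n-1$. By the Darboux theorem, there are homogeneous canonical coordinates $x=(y,z)$, $\xi=(\eta,\zeta)$, $y\in\R^k$, in which $\Sigma=\{\eta=0\}$. The \emph{leaves} of $\Sigma$ are the $k$-dimensional manifolds obtained by varying $y$.

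A \emph{lattice} in a module $N$ is a finitely generated $\E_\rho(0)$-submodule that generates $N$. Following \cite{KO}, we call $N$ \emph{$\Sigma$-regular} if it has a lattice stable under all $P\in\E_\rho(1)$ whose symbols of order one vanish on $\Sigma$. If $\rho\notin\Sigma$, this forces $N=0$, by Nakayama's lemma.

If $L$ is a stable lattice, so is $\E_\rho(m)L$. Hence each lattice in a $\Sigma$-regular module lies in a stable one. Regularity passes to submodules and quotients. It passes to extensions as well: lift generators of a stable lattice in the quotient, and add a large stable lattice in the submodule. It also persists at nearby points, being expressed by finitely many relations. So each module $N$ has a largest $\Sigma$-regular submodule $N_\Sigma$, and $(N/N_\Sigma)_\Sigma=0$.

The last fact that we quote is the structure theorem of Kashiwara and Oshima \cite[\S1]{KO}.
\begin{itemize}
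\item[(E4)] If $\Sigma=\{\eta=0\}$, then each $\Sigma$-regular module is generated by finitely many elements annihilated by $D_{y_1},\dots,D_{y_k}$.
\end{itemize}

Let $\Sigma=\{\eta=0\}$, and let $V=\{(y,0;\rho')\}$ be a leaf. Denote by $\E'$ the ring of germs at $\rho'$ of operators in the variables $z$, and put $\mathcal L=\E/\sum_j\E D_{y_j}$. For an $\E'$-module $N'=(\E')^a/K$, set
\[
TN'=\mathcal L^a/\E K .
\]
This is a $\Sigma$-regular coherent sheaf near $V$, invariant under translations in $y$. We use the same symbol for its stalks. The next lemma is a known consequence of (E4); compare \cite{DS}.

\begin{lemma}\label{lem_T}
At each point of $V$, every $\Sigma$-regular module has the form $TN'$. Moreover, $N'\subset TN'$, and every submodule of $TN'$ is generated by its intersection with $N'$.
\end{lemma}

\begin{proof}
The elements of $\mathcal L$ are represented uniquely by operators $A(y,z,D_z)$, and $D_{y_j}$ acts by differentiating $A$. So the elements annihilated by all $D_{y_j}$ form $\E'$. By (E4), a $\Sigma$-regular module is a quotient of some $\mathcal L^a$, and every submodule of $\mathcal L^a$ is generated by its intersection with $(\E')^a$. Freezing $y$ at the base point gives a map $TN'\to N'$ which is a left inverse of $N'\to TN'$.
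\end{proof}

In particular, a homomorphism from $TN'$ is injective if it is injective on $N'$. It follows that $T$ is exact, and that it identifies the submodules of $N'$ with those of $TN'$.

The proof of the next lemma adapts Kac's argument \cite{K} that the elements of a Lie algebra acting locally finitely form a subalgebra; see also \cite{F}.

\begin{lemma}\label{lem_J}
Let $N\ne0$ be a module. Consider all defining functions $p$, of degree one, of involutive hypersurfaces along which $N$ is regular. Let $J$ be their span over the analytic germs of degree zero. Then $J$ is closed under Poisson brackets, and $N$ has a lattice stable under all $P\in\E_\rho(1)$ with symbol in $J$.
\end{lemma}

\begin{proof}
By Krull's intersection theorem, membership in $J$ can be tested on finite jets at $\rho$. Let $p$, $q$ be two of the defining functions, and choose coordinates with $p=\eta_1$. By Lemma~\ref{lem_T}, $N$ is the stalk of a sheaf invariant under translations in $y_1$. That sheaf is regular along $\{q=0\}$ near $\rho$. Hence $N$ is regular along $\{q_t=0\}$ for all small translates $q_t$ of $q$ in $y_1$. So $q_t\in J$, and $\{p,q\}=\partial_tq_t|_{t=0}\in J$. The Leibniz rule gives the first claim.

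Choose generators $p_1,\dots,p_r$ of $J$ among the defining functions, and operators $P_j$ with those symbols. The commutators $[P_i,P_j]$ lie in $\E(0)+\sum_l\E(0)P_l$. The ring $\mathcal A$ generated by $\E_\rho(0)$ and the $P_j$ is therefore
\[
\mathcal A=\sum_{m_1,\dots,m_r}\E_\rho(0)P_1^{m_1}\cdots P_r^{m_r}.
\]
Given a lattice $L$, choose lattices $L\subset L_r\subset\dots\subset L_1$ with $P_jL_j\subset L_j$. Then $\mathcal AL\subset L_1$. So $\mathcal AL$ is a lattice, and it has the required property.
\end{proof}

\begin{lemma}\label{lem_two}
Let $V$ be the leaf of $\Sigma=\{\eta=0\}$ through $\rho=(0,0;\rho')$, and let $\Sigma'$ be an involutive manifold, closed in a neighborhood of $\rho$.

(a) Suppose that $\rho\in\Sigma'$, and that the leaf of $\Sigma'$ is not contained in $V$, as a germ at $\rho$. Then either only the zero module is regular along both $\Sigma$ and $\Sigma'$, or all such modules are regular along one involutive hypersurface $\Sigma''=\{\eta=0,\ q(z,\zeta)=0\}$ of $\Sigma$.

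(b) There is a ball $B\subset V$ about $\rho$, independent of $N'$, such that if $TN'$ is $\Sigma'$-regular at some point of $B$, then it is $\Sigma'$-regular at $\rho$.
\end{lemma}

\begin{proof}
Let $p_j$ be defining functions of $\Sigma'$.

(a) Suppose that $N\ne0$ is regular along both, and let $J$ be as in Lemma~\ref{lem_J}. It contains the $p_j$ and the $\eta_i$, so it is closed under $\partial_y$. By Taylor's formula, tested on jets, it contains the functions
\[
q_{j\alpha}(z,\zeta)=\partial_y^\alpha p_j\big|_{y=0,\,\eta=0},
\]
which do not depend on $N$. They vanish at $\rho'$, since $N\neq0$.

Suppose that all $\dd q_{j\alpha}(\rho')$ are multiples of $\zeta\cdot\dd z$. By analyticity, at every point of $V$ we then have $p_j=0$ and $\partial_yp_j=0$, and $\dd_{z,\zeta}p_j$ is a multiple of $\zeta\cdot\dd z$. So the Hamilton fields $H_{p_j}$ are tangent to the cone over $V$, and the leaf of $\Sigma'$ lies in $V$. This was excluded. Hence some $q=q_{j\alpha}$ defines an involutive hypersurface of $\Sigma$, and $N$ is regular along it by Lemma~\ref{lem_J}.

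(b) If $\rho\notin\Sigma'$, take $B$ disjoint from $\Sigma'$; the hypothesis then gives $N'=0$. Otherwise, take $B$ in the domain of the $p_j$. Let $TN'\ne0$ be $\Sigma'$-regular at $\rho_1\in B$, and form $J$ at $\rho_1$. Consider the translate of $p_j$ by $c$ in the variable $y$, where $\rho_1+c\in B$. Its jets at $\rho_1$ are analytic in $c$, and all its $c$-derivatives at $c=0$ lie in $J$. Hence every such translate lies in $J$. Take $\rho_1+c=\rho$, and use Lemma~\ref{lem_J} and the translation invariance of $TN'$.
\end{proof}

\subsection{Covers}
A sum of modules regular along different manifolds can be filtered by taking the summands in any order. We keep only this property.

\begin{definition}
A finite indexed family $\cT$ of involutive manifolds \textbf{covers} a module $N$ if for every ordering $\Sigma_1,\dots,\Sigma_m$ of $\cT$ there is a filtration $0=N_0\subset\dots\subset N_m=N$ in which each $N_j/N_{j-1}$ is $\Sigma_j$-regular.
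\end{definition}

The empty family covers only the zero module, and members that miss $\rho$ may be discarded. The existence of a filtration for a given ordering passes to submodules, quotients and finite direct sums, and persists at nearby points. The same is then true of being covered by $\cT$. Enlarging $\cT$ also preserves it. For $\cT\ne\emptyset$,
\begin{equation}\label{rec}
\cT\text{ covers }N\iff\cT\setminus\{\Sigma\}\text{ covers }N/N_\Sigma\text{ for each }\Sigma\in\cT.
\end{equation}

\begin{lemma}\label{lem_repl}
Let $\cT$ and $\cT'$ cover $N$, with all members passing through $\rho$, and let $\Sigma\in\cT$. Suppose that no member of $\cT'$ has its leaf at $\rho$ contained in that of $\Sigma$. Then $\cT$ still covers $N$ after $\Sigma$ is replaced by a suitable finite, possibly empty, family of involutive hypersurfaces of $\Sigma$.
\end{lemma}

\begin{proof}
A non-zero module is \emph{uniform} if any two of its non-zero submodules have non-zero intersection. A \emph{chain} is a sequence of surjections $N\to U_1\to\dots\to U_r$, $r\ge1$, with all $U_i$ uniform. We claim that a family covers $N$ if and only if, for each chain, it has a member $\Sigma_0$ with $(U_i)_{\Sigma_0}\ne0$ for all $i$. This is clear for the empty family.

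Suppose that for some chain, each member $\Sigma_j$ has an index $i_j$ with $(U_{i_j})_{\Sigma_j}=0$. Order the family so that $i_1\le i_2\le\cdots$. If there were a filtration for this ordering, induction on $j$ would show that $N_j$ maps to zero in $U_{i_j}$. Then $U_r=0$, a contradiction.

Conversely, suppose that $N$ has no filtration for the ordering $\Sigma_1,\dots,\Sigma_m$. Then $Q=N/N_{\Sigma_1}$ has none for $\Sigma_2,\dots,\Sigma_m$. Being Noetherian, $Q$ embeds in a direct sum of finitely many uniform quotients; take as few as possible. Then $Q$ meets each summand non-trivially. Since $Q_{\Sigma_1}=0$, no summand has a non-zero $\Sigma_1$-regular submodule. One summand, $U_1$, has no filtration for $\Sigma_2,\dots,\Sigma_m$. Repeating the argument with $U_1$, we get a chain with $(U_j)_{\Sigma_j}=0$ for all $j$. This proves the claim.

Replace $\Sigma$ by the hypersurfaces $\Sigma''$ that Lemma~\ref{lem_two}(a) assigns to the members $\Sigma'$ of $\cT'$. We need only check the chains with $(U_i)_\Sigma\neq0$ for all $i$. For such a chain, choose $\Sigma'\in\cT'$ with $(U_i)_{\Sigma'}\neq0$ for all $i$. By uniformity, each $(U_i)_\Sigma\cap(U_i)_{\Sigma'}$ is non-zero. So the corresponding $\Sigma''$ exists, and $(U_i)_{\Sigma''}\ne0$ for all $i$.
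\end{proof}

We say that $\cT$ covers a germ $u\in\cC_\rho$ if it covers $\E_\rho u$. Then it covers the nearby germs of $u$ too, since they generate quotients of the stalks of a coherent extension of $\E_\rho u$. The main step is the following lemma. For $\cT=\emptyset$ it is the usual propagation of singularities.

\begin{lemma}\label{lem_prop}
Let $u$ be a section of $\cC$ near $\rho\in\Sigma$, and let $V$ be the leaf of $\Sigma$ through $\rho$. Suppose that $\cT\cup\{\Sigma\}$ covers $u_\rho$, and that $\cT$ does not. Then $\cT$ does not cover $u_{\rho_1}$ for any $\rho_1\in V$ near $\rho$.
\end{lemma}

\begin{proof}
Assume that $\Sigma=\{\eta=0\}$. Let $\cN$ be any coherent sheaf whose stalk at $\rho$ is covered by $\cT\cup\{\Sigma\}$ but not by $\cT$. Let $\cR=TR'$ be a coherent subsheaf with stalk $(\cN_\rho)_\Sigma$. We prove the following by induction on the size of $\cT$.
\begin{itemize}
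\item[($*$)] For $\rho_1\in V$ near $\rho$, and every submodule $K\subset\cN_{\rho_1}$ with $K\cap\cR_{\rho_1}=0$, the family $\cT$ does not cover $\cN_{\rho_1}/K$.
\end{itemize}

By \eqref{rec}, $\cT$ covers $\cN/\cR$ near $\rho$. Since $\cN_{\rho_1}$ embeds in $\cN_{\rho_1}/K\oplus(\cN/\cR)_{\rho_1}$, it is enough to treat $K=0$. If $\cT=\emptyset$, then $\cN=TR'$ with $R'\ne0$, and so $\cN_{\rho_1}\neq0$.

Otherwise, \eqref{rec} gives $\Sigma_1\in\cT$ such that $\cT_1=\cT\setminus\{\Sigma_1\}$ does not cover $\cN_\rho/(\cN_\rho)_{\Sigma_1}$, while $\cT_1\cup\{\Sigma\}$ does. Let $\cQ$ be a coherent quotient of $\cN$ with this stalk, and let $TR_1'\subset\cQ$ extend $(\cQ_\rho)_\Sigma$. Put $K_1=(\cQ_{\rho_1})_{\Sigma_1}$.

By Lemma~\ref{lem_T}, we have $K_1\cap TR_1'=TR''$ at $\rho_1$, for some $R''\subset R_1'$. By Lemma~\ref{lem_two}(b), $TR''$ is also $\Sigma_1$-regular at $\rho$. But $(\cQ_\rho)_{\Sigma_1}=0$, so $R''=0$. The induction hypothesis now shows that $\cT_1$ does not cover $\cQ_{\rho_1}/K_1$. By \eqref{rec}, $\cT$ does not cover $\cQ_{\rho_1}$, and hence does not cover $\cN_{\rho_1}$. This proves ($*$).

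Now let $\cN$ extend $\E_\rho u$, and let $K$ be the kernel at $\rho_1$ of the natural map $\cN\to\cC$. Then $\cN_{\rho_1}/K=\E_{\rho_1}u$. A non-zero element of $R'$ is a section of $\cN$ along $V$, annihilated by $D_y$, whose image in $\cC_\rho$ is not zero. By (E3), its image in $\cC_{\rho_1}$ is not zero either. Thus $K\cap R'=0$, and $K\cap\cR_{\rho_1}=0$ by Lemma~\ref{lem_T}. The lemma follows from ($*$).
\end{proof}

\begin{definition}
A \textbf{$d$-cover} of $u\in\cC_\rho$ is a cover by germs of involutive manifolds through $\rho$, each of codimension at least $d$. If one exists, $u$ has \textbf{depth at least $d$}. In that case, $\cV_d(u)$ is the set of $d$-dimensional germs at $\rho$ which occur, in every $d$-cover of $u$, as the leaf of some member.
\end{definition}

\begin{proof}[Proof of Proposition~\ref{pr_depth}]
We first restate Lemma~\ref{lem_repl}. Let $\Sigma$ be a member of codimension $d$ of a $d$-cover of $u$, whose leaf $V$ is not in $\cV_d(u)$. Some $d$-cover has no leaf equal to $V$. Its leaves have dimension at least $d$, so none is contained in $V$. Hence \emph{$\Sigma$ can be replaced by finitely many involutive hypersurfaces of $\Sigma$.}

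(a) The whole cotangent bundle covers every germ, the empty family covers the zero germ, and an $n$-cover must be empty. If $\cV_d(u)=\emptyset$, replace the members of codimension $d$ one at a time.

(b) The module $\E_\rho u$ is a subquotient of $\bigoplus_j\E_\rho u_j$. So the union of any $d$-covers of the $u_j$ is a $d$-cover of $u$.

(c) By Lemma~\ref{lem_T}, the module generated by $1\otimes u$ is $T(\E_\rho u)$. For an involutive manifold $\Sigma\subset T^*X$, put $\tilde\Sigma=\{\eta=0\}\times\Sigma$. A module $N'$ is $\Sigma$-regular if and only if $TN'$ is $\tilde\Sigma$-regular. Indeed, a stable lattice in $N'$ generates one in $TN'$. Conversely, a stable lattice $L\subset TN'$ lies in $\E(0)L'$ for some lattice $L'\subset N'$. Freezing $y$ shows that $L\cap N'\subset L'$, so $L\cap N'$ is a stable lattice.

Hence $\Sigma\mapsto\tilde\Sigma$ identifies the $d$-covers of $u$ with the $(d+k)$-covers of $1\otimes u$ whose members lie in $\{\eta=0\}$. This gives the depth of $1\otimes u$ and the inclusion $\subset$. If $\R^k\times Y\notin\cV_{d+k}(1\otimes u)$, start from one of these covers and replace all members with leaf $\R^k\times Y$. The new members still lie in $\{\eta=0\}$. We get a $d$-cover of $u$ without the leaf $Y$, so $Y\notin\cV_d(u)$.

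(d) Choose a $d$-cover $\cT$ of $u_\rho$ with as few members with leaf $V$ as possible. It covers $u$ near $\rho$, which proves the first claim. Shrink $V$ to a small ball about $\rho$.

Suppose that no member has leaf $V$ at $\rho$. Then none has leaf $V$ at any $\rho_1\in V$. Otherwise its defining functions would vanish on $V$, and their Hamilton fields would be tangent to the cone over $V$, near $\rho_1$, and by analyticity also near $\rho$. So both sides of the equivalence are false.

Suppose now that $\Sigma\in\cT$ has leaf $V$ at $\rho$. By the choice of $\cT$, we have $V\in\cV_d(u_\rho)$. Assume that $V\notin\cV_d(u_{\rho_1})$ for some $\rho_1\in V$. At $\rho_1$, replace $\Sigma=\{\eta=0\}$ by hypersurfaces $\{\eta=0,\ q_j(z,\zeta)=0\}$, and call the new family $\cT^*$. The $q_j$ do not depend on $y$, so $\cT^*$ is defined along all of $V$. The family $\cT^*\cup\{\Sigma\}$ covers $u$ at every point of $V$. The set of points of $V$ at which $\cT^*$ covers $u$ is open and contains $\rho_1$. It is closed by Lemma~\ref{lem_prop}. It therefore contains $\rho$, contrary to the choice of $\cT$.
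\end{proof}

\section{Stability and generic metrics}

\begin{proof}[Proof of Theorem~\ref{thm_stab}]
Countably many charts carry all the data. Let $E$ be the space of $f\in H^{s-1}$ supported in $M$ for which $\IG f$ is smooth. With the $H^{s-1}$ norm of $f$ and the $C^\infty$ seminorms of $\IG f$, it is a Fr\'echet space. By Proposition~\ref{pr_reg}, $E\subset H^s$, and the inclusion is continuous by the closed graph theorem.

If the theorem fails, there are $f_j\in E$ with $\|f_j\|_{H^s}=1$ and $\IG f_j\to0$ in $C^\infty$. A subsequence converges in $H^{s-1}$, and its limit is $0$ by Theorem~\ref{thm_inj}. That subsequence tends to $0$ in $E$, hence in $H^s$, which is a contradiction.
\end{proof}

To perturb the metric we need an estimate without loss of derivatives. For geodesics, the Wronskian of two Jacobi fields is constant. So the partners of $(\gamma(0),\xi)$ occur exactly at the zeros $t\neq0$ of the Jacobi field with $J(0)=0$, $J'(0)=\xi^\sharp$. Call $g\in\mathcal G$ \emph{good} if each non-zero covector over $M$ is normal to a maximal geodesic on which it has no partner over $M$.

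\begin{lemma}\label{lem_good}
For $n\ge3$, the good metrics are open and dense in $\mathcal G$.
\end{lemma}

\begin{proof}
The lengths of maximal geodesics are bounded, and the zeros $t\ne0$ stay away from $0$, locally uniformly in $g$. So the absence of partners over $M$ is an open condition. Openness of the set of good metrics follows from the compactness of $S^*M$.

To prove density, fix $g\in\mathcal G$ and $\rho_0\in S^*M$. Infinitely many directions are normal to $\rho_0$, and a maximal geodesic passes through a point only finitely many times. So we can choose $2n$ normal directions $v_i$ whose maximal geodesics $\gamma_i$ are distinct as unoriented curves. These have finitely many intersections and self-intersections. Extend the $v_i$ to smooth fields of directions $v_i(\rho)$ normal to $\rho$, for $\rho$ near $\rho_0$.

For the metrics $g_\lambda=\exp(2\sum_k\lambda_k\phi_k)g$, with the $\phi_k$ to be chosen, let $J_i$ be the Jacobi field associated with $\rho$ and $v_i(\rho)$. Using normal parallel frames, put
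\[
F(\lambda,\rho,t_1,\dots,t_{2n})=\big(J_1(t_1),\dots,J_{2n}(t_{2n})\big)\in\R^{2n(n-1)}.
\]
At $\lambda=0$, $\rho=\rho_0$, this map has finitely many zeros with all $t_i\ne0$ and $\gamma_i(t_i)\in M$. We claim that finitely many $\phi_k$ make $\partial_\lambda F$ surjective at all of them.

Fix such a zero and an index $i$. Choose an interval between $0$ and $t_i$ on which $\gamma_i$ meets neither the other geodesics nor the rest of itself. Let $\phi$ be supported near that arc, with $\phi=0$ and $\dd\phi=0$ on $\gamma_i$. The perturbation by $\phi$ preserves all the $\gamma_j$, and the fields $J_j$ for $j\ne i$. It changes the curvature operator along $\gamma_i$ by $-\lambda A(t)$, where $A$ is the normal Hessian of $\phi$. Here $A$ can be any smooth symmetric matrix function supported in the interval. For a normal Jacobi field $K$ with $K(t_i)=0$, the Jacobi equation gives
\[
\langle\partial_\lambda J_i(t_i),K'(t_i)\rangle=-\int_0^{t_i}\langle AJ_i,K\rangle\,\dd t .
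\]
If $K\neq0$, the zeros of $J_i$ and $K$ are isolated, so some $A$ makes the integral non-zero. The vectors $\partial_\lambda J_i(t_i)$ therefore span the normal space, and the claim follows.

Surjectivity persists nearby, and also when more functions $\phi_k$ are added. Cover $S^*M$ by finitely many of the resulting neighborhoods, and use all the corresponding $\phi_k$ together. For small $\lambda$, a covector with a partner over $M$ on every normal geodesic of $g_\lambda$ gives a zero of one of the maps $F$ at which $\partial_\lambda F$ is surjective. Such zeros form a manifold of codimension $2n(n-1)$. The variables $(\rho,t)$ have dimension $4n-1$, and $4n-1<2n(n-1)$ for $n\ge3$. So the projection of that manifold to the $\lambda$-space has measure zero, and $g_\lambda$ is good for almost all small $\lambda$.
\end{proof}

\begin{lemma}\label{lem_apriori}
Let $g_0$ be good, and let $w_0$ be smooth without zeros. For $(g,w)$ near $(g_0,w_0)$, and with a uniform constant,
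\[
\|f\|_{L^2(M)}\le C\|I_{g,w}f\|_{H^{1/2}}+C\|f\|_{H^{-1}}.
\]
\end{lemma}

\begin{proof}
Given $\rho\in S^*M$, choose a normal geodesic on which it has no partner over $M$. The computation in Lemma~\ref{lem_fio} is valid for smooth data. It shows that, microlocally near $\zeta$ and up to a smoothing operator, $I_{g,w}f=\Phi(1\otimes f)$. Here $\Phi$ is an elliptic Fourier integral operator of order $-1/2$ associated with a canonical graph.

Apply a microlocal parametrix of $\Phi$ \cite[\S25.3]{H}, followed by a cutoff near $(0,0;\rho)$. We obtain
\[
\psi(y)\,Bf=QI_{g,w}f+Rf .
\]
Here $0\neq\psi\in C_0^\infty(\R^{n-2})$, the operator $B$ is pseudodifferential of order $0$ and elliptic at $\rho$, $Q:H^{1/2}\to L^2$ is bounded, and $R$ is smoothing. The same cutoffs serve for all nearby $(g,w)$. The phases and amplitudes depend continuously on $(g,w)$ in $C^\infty$, so the bounds on $Q$ and $R$ are locally uniform. The elliptic sets of finitely many such $B$ cover $S^*M$, and the estimate follows.
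\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_gen}]
We pass from analytic to generic data along the lines of \cite{FSU,SU1}. Let $g_0$ be good and analytic, and let $w_0$ be analytic without zeros. Take for $X$ the interior of $M_1$. Let $\Gamma$ consist of the geodesic segments with endpoints outside $M$ that contain every passage of their maximal geodesic through $M$. This family is admissible by (ii), so $I_{g_0,w_0}$ is injective by Theorem~\ref{thm_inj}.

We claim that \eqref{est} holds uniformly near $(g_0,w_0)$. If not, there are $(g_j,w_j)\to(g_0,w_0)$ and $f_j$ with $\|f_j\|_{L^2(M)}=1$ and $\|I_{g_j,w_j}f_j\|_{H^{1/2}}\to0$. A subsequence converges to some $f$, weakly in $L^2$ and strongly in $H^{-1}$. By Lemma~\ref{lem_apriori}, $f\ne0$. Passing to the limit in the sense of distributions gives $I_{g_0,w_0}f=0$, a contradiction.

Analytic metrics and weights are dense in $C^\infty$. By Lemma~\ref{lem_good}, the pairs $(g_0,w_0)$ as above are therefore dense. The union of their neighborhoods is the required set. The same argument applies with $w=w_0$ fixed.
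\end{proof}

\end{document}
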